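\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\mA}{\mathcal A}
\newcommand{\mG}{\mathcal G}
\newcommand{\mK}{\mathcal K}
\newcommand{\mM}{\mathcal M}
\newcommand{\mP}{\mathcal P}
\newcommand{\mT}{\mathcal T}
\newcommand{\mU}{\mathcal U}
\newcommand{\mW}{\mathcal W}
\newcommand{\fK}{\mathfrak K}
\newcommand{\hL}{\widehat L}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}

\begin{document}

\title[Wave operators for $N$-body Schr\"odinger operators]{$L^p$ boundedness of wave operators for $N$-body Schr\"odinger operators}
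\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Schr\"odinger operator $H=H_0+\sum_{i<j}V_{ij}(x_i-x_j)$ for any number of particles in dimension $d\geq3$, with real Schwartz pair potentials of any size. We show that the wave operators are bounded and invertible on $L^p$ for all $1<p<\infty$ if and only if $H\geq\eps H_0$ for some $\eps>0$. This covers all nonnegative potentials. The range of $p$ is sharp: unlike in the two-body problem, the wave operators are unbounded on $L^1$ and $L^\infty$ as soon as one particle interacts with two others.
\end{abstract}

\maketitle

\section{Introduction}

We study the wave operators associated with the $N$-body Schr\"odinger equation
$$
i\psi_t=-\sum_{j=1}^N\frac1{2m_j}\Delta_{x_j}\psi+\sum_{i<j}V_{ij}(x_i-x_j)\psi,\qquad x_j\in\R^d .
$$
Throughout, $N\geq2$, $d\geq3$, the masses $m_j$ are positive, and the $V_{ij}$ are real Schwartz functions. We remove the center of mass and work on $X=\{x:\sum m_jx_j=0\}$, with inner product $\sum 2m_jx_j\cdot y_j$ and dimension $n=d(N-1)$. The kinetic energy is then $H_0=-\Delta_X$, and $H=H_0+V$ with $V=\sum_{i<j}V_{ij}$.

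The wave operators
$$
W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0}
$$
exist on $L^2(X)$, \cite{RS}. When they are unitary,
\begin{equation}\label{eq:inter}
f(H)=W_\pm f(H_0)W_\pm^*
\end{equation}
for all Borel functions $f$. Bounds for $W_\pm$ on $L^p$ therefore carry $L^p\to L^q$ estimates for functions of the Laplacian over to $H$.

For $N=2$, that is, for one decaying potential, Yajima \cite{Yaj1,Yaj3} proved such bounds for $1\leq p\leq\infty$ when zero is neither an eigenvalue nor a resonance. A threshold obstruction can shorten this range, as in the work of Erdo\u{g}an, Green and LaMaster \cite{EGL}, which is our starting point. These arguments need $V$ to decay in every direction. When $N\geq3$, each $V_{ij}$ is constant along a subspace of codimension $d$. Our goal is an $L^p$ theory for all $N$, under the following spectral condition.

\begin{defin}
We call $H$ subcritical if $H\geq\eps H_0$ for some $\eps>0$.
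\end{defin}

For $N=2$ this says that $H$ has no negative eigenvalue, and no eigenvalue or resonance at zero. For any $N$ it holds if all $V_{ij}\geq0$. By Hardy's inequality, it also holds if the negative parts of the $V_{ij}$ are small. Our main result is

\begin{theorem}\label{thm:main}
Let $N\geq2$ and $d\geq3$. The following are equivalent.
\begin{enumerate}[i)]
\item $H$ is subcritical.
\item $W_\pm$ extend to bounded invertible operators on $L^p(X)$ for every $1<p<\infty$.
\end{enumerate}
In this case $\sup_{t\in\R}\|e^{itH}e^{-itH_0}\|_{L^p\to L^p}<\infty$ for $1<p<\infty$.
\end{theorem}

The endpoints in Yajima's theorem survive only when the system is a product of two-body systems.

\begin{theorem}\label{thm:end}
Let $H$ be subcritical and $p\in\{1,\infty\}$. Then $W_\pm$ are bounded on $L^p(X)$ if and only if the pairs $\{i,j\}$ with $V_{ij}\not\equiv0$ are mutually disjoint.
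\end{theorem}

Combining Theorem~\ref{thm:main} with \eqref{eq:inter} gives the following.

\begin{corollary}
Let $H$ be subcritical and $1<p,q<\infty$. There is a constant $C$ such that for every bounded Borel function $f$,
$$
C^{-1}\|f(H_0)\|_{L^p\to L^q}\leq\|f(H)\|_{L^p\to L^q}\leq C\|f(H_0)\|_{L^p\to L^q}.
$$
\end{corollary}

For instance, in this range the Schr\"odinger, wave and Klein--Gordon evolutions of $H$ obey the free decay estimates. The Bochner--Riesz means of $H$ are bounded for the same exponents as those of $-\Delta$ on $\R^n$.

We have not tried to minimize the decay or smoothness of the potentials. We also do not determine which $L^p$ bounds remain when a cluster of particles has a bound state or a threshold resonance. Our proof uses the pseudoconformal symmetry, so unlike \cite{EGL} it is limited to second order operators.

We briefly recall earlier work. For one decaying potential, Beceanu and Schlag \cite{BS} gave a structure formula for $W_\pm$ in $\R^3$, and Erdo\u{g}an and Green \cite{EG} extended Yajima's theorem to $(-\Delta)^m+V$. Threshold eigenvalues were treated in \cite{GG,EGL}, among others. More recently, Cheng, Soffer, Wu and Yao \cite{CSWY} handled resonances in low even dimensions, and Cheng, Miao and Yao \cite{CMY} studied the endpoints.

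For $N$ bodies the known theory is mostly on $L^2$. Unitarity of $W_\pm$ is due to Iorio and O'Carroll \cite{IO} for weak potentials and to Lavine \cite{Lav} for repulsive ones. Sigal and Soffer \cite{SS} proved asymptotic completeness in general. Stationary methods were developed by Faddeev \cite{Fad}, Hagedorn \cite{Hag} and Sigal \cite{Sig}. The closest result to ours that we know in the literature is Hong's Strichartz estimate for small interactions, \cite{Hong}. To our knowledge, for general $N$ Theorem~\ref{thm:main} is new even for small potentials.

As in \cite{EGL}, we factor the potential and invert an operator $M$ built from the free resolvent. Here $M$ is not a compact perturbation of the identity, and for $N\geq4$ we only have strong continuity in the energy. We proceed in three steps.
\begin{enumerate}[(1)]
\item On each dyadic time interval, a pseudoconformal transformation turns $L^p$ into the Fourier--Lebesgue space $\hL^p$, on which the free evolution is an isometry. The potential becomes slowly time dependent.
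\item We show that the part of $M^{-1}$ which links all the particles is compact and norm continuous on $L^2$, up to the real axis. Interpolation then gives a limiting absorption principle on $\hL^p$.
\item The same norm continuity shows that this part hardly couples distant time scales, which lets us sum over the dyadic intervals.
\end{enumerate}

Several ingredients are borrowed. The factorization is Kato's \cite{Kato}, and the separate treatment of overlapping and disjoint pairs on $L^2$ comes from \cite{IO}. The $L^p$ boundedness of $e^{itH_0}Ve^{-itH_0}$ goes back to \cite{JSS}, and was applied to wave operators by Soffer and Wu \cite{SW}. Space-time Fourier--Lebesgue norms appear in \cite{Gr}. Our parametrix is of Weinberg--van Winter type, \cite{RS}, with the combinatorics of \cite{Pol}. The ordering of partly commuting factors in Lemma~\ref{lem:words} is that of \cite{CF}. Theorem~\ref{thm:end} rests on the well known double scattering pole of the three-body amplitude, \cite{Fad,RST}.

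The plan of the paper is this. In Section~\ref{sec:prelim} we introduce the norms and reduce the sufficiency in Theorem~\ref{thm:main} to Propositions~\ref{prop:free} and~\ref{prop:main}. Section~\ref{sec:free} proves the first of these and treats decoupled clusters. Section~\ref{sec:M} contains the stationary theory. In Section~\ref{sec:main} we prove Proposition~\ref{prop:main} and the necessity in Theorem~\ref{thm:main}. Section~\ref{sec:end} treats the endpoints.

\section{Preliminaries}\label{sec:prelim}

We write $\la x\ra=(1+|x|^2)^{1/2}$ and $D=-i\nabla$, and $A\les B$ means $A\leq CB$. The Fourier transform is unitary, and $\|f\|_{\hL^p}=\|\widehat f\|_p$. All operators are defined on $L^2$, and an $L^p$ bound means a bound on $L^2\cap L^p$. Such bounds pass to strong limits in $L^2$.

For a set $C$ of particles, let $X^C=\{x\in X:x_j=0\text{ for }j\notin C\}$ and let $X_C$ be its orthogonal complement. We write $x=x^C+x_C$ accordingly. The letters $a,b$ denote pairs of particles, so that $V_a$ is a Schwartz function of $x^a\in X^a\cong\R^d$. We use three elementary facts.
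\begin{enumerate}
\item[(G1)] If $B\cap C=\emptyset$, then $X^B\perp X^C$.
\item[(G2)] If $a\cap b\neq\emptyset$, the orthogonal projection $X^a\to X^b$ is invertible.
\item[(G3)] If $a_0,\dots,a_k$ are the edges of a connected graph on $\{1,\dots,N\}$, then $|x|\les\sum|x^{a_i}|$.
\end{enumerate}

Let $H^C=-\Delta_{X^C}+\sum_{a\subset C}V_a$ on $L^2(X^C)$. For a partition $\alpha$ of the particles into $|\alpha|$ blocks, let $V^\alpha$ be the sum of those $V_a$ for which $a$ lies in a block. We call $\alpha$ proper if $|\alpha|\geq2$. Choose $y\in X$ with $y_i=y_j$ exactly when $i,j$ are in the same block. Then
\begin{equation}\label{eq:translate}
V(x+\lambda y)\to V^\alpha(x)\quad\text{boundedly and pointwise as }\lambda\to\infty .
\end{equation}
So if $H$ is subcritical, then so is $H_0+V^\alpha$. Taking $\alpha$ to consist of $C$ and singletons, and letting the momentum in $X_C$ tend to zero, we see that $H^C$ is subcritical too. Conversely, $H_0+V^\alpha$ is subcritical if $H^C$ is for every block $C$ of $\alpha$.

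Put $v_a=\la x^a\ra^{-2d}$ and $U_a=V_a/v_a^2$. Let $vf=(v_af)_a$ and $U=\operatorname{diag}(U_a)$, so that $V=v^*Uv$. Likewise $V^\alpha=v^*U^\alpha v$. The Fourier transform $\widehat v_a$ on $X^a$ is $C^1$, and it decays rapidly together with its gradient.

We work in the interaction picture. For an operator $Q$ set $Q[t]=e^{itH_0}Qe^{-itH_0}$. If $q$ is a function of $x^a$, then $q[t]=q(x^a+2tD^a)$ acts in the variable $x^a$ only. The propagator
$$
\Omega(t,t')=e^{itH_0}e^{-i(t-t')H}e^{-it'H_0}
$$
satisfies $i\partial_t\Omega=V[t]\Omega$. On a bounded time interval $J=[t_1,t_2]$ we define
\begin{gather*}
\mA f(t)=v[t]f,\qquad \mA_Vf(t)=v[t]\Omega(t,t_1)f,\qquad \mU F(t)=U[t]F(t),\\
\mG_VF(t)=i\int_{t_1}^tv[t]\,\Omega(t,t')\,v[t']^*F(t')\,dt',\qquad \mM=I+\mU\mG_0 ,
\end{gather*}
where $\mG_0$ is $\mG_V$ for $V=0$. Duhamel's formula gives $\mG_V=\mG_0-\mG_0\mU\mG_V=\mG_0-\mG_V\mU\mG_0$, and
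\begin{gather}
\mM^{-1}=I-\mU\mG_V,\qquad \mG_V=\mG_0\mM^{-1},\label{eq:Minv}\\
\mA_V=(I-\mG_V\mU)\mA,\qquad \Omega(t_2,t_1)=I-i\mA^*\mU\mA_V.\label{eq:Omega}
\end{gather}

We measure these operators in two ways. Functions on $J$ are extended by zero. For the \emph{momentum norm}, $J$ is arbitrary and
$$
\Phi g(E)=(2\pi)^{-1/2}\int e^{iEt}g(t)\,dt .
$$
For the \emph{position norm}, we require $J\subset[1,\infty)$, put $J_j=[2^j,2^{j+1})$, and let
$$
\Phi g(j,E)=(2\pi)^{-1/2}\int_{J_j}e^{-iE4^j/t}g(t)\,\frac{2^j}t\,dt,\qquad j=0,1,2,\dots
$$
Thus on $J_j$ we take the Fourier transform in the variable $s=-4^j/t$. In both cases $\Phi$ is an $L^2$ isometry, with counting measure in $j$.

\begin{defin}
Let $\Psi$ apply $\Phi$ in each time variable and,in the momentum case only, the Fourier transform in $x$. For an operator $\mT$ between spaces of functions on $X$, $J\times X$ or $J^2\times X$, put
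$$
\|\mT\|_p=\|\Psi\mT\Psi^*\|_{L^p\to L^p}.
$$
We say that $\mT$ is admissible if, for each $1<p<\infty$, this norm is bounded independently of $J$.
\end{defin}

On functions of $x$ alone, these are the operator norms on $\hL^p$ and on $L^p$ respectively. Products and adjoints of admissible operators are admissible. By M.~Riesz's theorem, so are multiplication by the indicator of a time interval and by $\one_{t'<t}$. An admissible operator stays admissible when further space or time variables are added as parameters. Finally, by the Riesz--Thorin theorem, a uniformly admissible family satisfies
\begin{equation}\label{eq:interp}
\|\mT\|_p\les\|\mT\|_2^{\gamma}\qquad\text{for some }\gamma=\gamma(p)>0,
\end{equation}
and $\|\mT\|_2$ is the ordinary operator norm.

\begin{prop}\label{prop:free}
The operators $\mA$, $\mU$ and $\mG_0$ are admissible in both norms.
\end{prop}

\begin{prop}\label{prop:main}
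If $H$ is subcritical, then $\mM^{-1}$ is admissible in both norms.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}, i) implies ii)]
By the propositions and \eqref{eq:Minv}, \eqref{eq:Omega}, the operators $\mG_V$, $\mA_V$ and $\Omega(t_2,t_1)$ are admissible. Hence $\Omega(t,1)$ and its adjoint $\Omega(1,t)$ are bounded on $L^p$ uniformly in $t\geq1$. Each $e^{ik\cdot x}[t]$ is an isometry of $L^p$, so $\|V[t]\|_{L^p\to L^p}\les\sum_a\|\widehat V_a\|_1$. The Dyson series then bounds $\Omega(t,0)^{\pm1}$ for $0\leq t\leq1$. Negative times follow by complex conjugation.

It remains to see that $W_\pm$ are unitary. By \eqref{eq:Omega}, for $1\leq t'<t$,
$$
\|\Omega(t,1)f-\Omega(t',1)f\|_2^2\les\int_{t'}^t\|v[\tau]\Omega(\tau,1)f\|_2^2\,d\tau .
$$
The integral over $[1,\infty)$ is finite since $\mA_V$ is admissible. So $\Omega(t,0)$ converges strongly as $t\to\infty$, as does $\Omega(0,t)$. Thus $W_+$ is unitary, and $W_+^{\pm1}$ inherit the $L^p$ bounds. Conjugation gives the same for $W_-$.
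\end{proof}

\section{Proof of Proposition~\ref{prop:free}}\label{sec:free}

The map $F(t)\mapsto e^{-itH_0}F(t)$ is a shear in the variables $(E,\xi)$. It preserves the momentum norm, and when we apply it we say that we use the Schr\"odinger picture. Let $\mW$ be the algebra of Fourier transforms of finite measures on $X$. Multiplication by $q\in\mW$ is bounded on $\hL^p$.

\begin{lemma}\label{lem:BV}
If $t\mapsto q_t$ is $C^1$ with values in $\mW$, then multiplication by $q_t[t]$ has momentum norm $\les\|q_{t_1}\|_{\mW}+\int_J\|\partial_tq_t\|_{\mW}\,dt$.
\end{lemma}

\begin{proof}
Use the Schr\"odinger picture and write $q_t=q_{t_1}+\int_J\one_{t>\tau}\,\partial_\tau q_\tau\,d\tau$.
\end{proof}

The next identity relates the two norms. Let $T=2^j$ and define a unitary operator $\mathcal L$ by $\widehat{\mathcal Lf}(\xi)=(2T)^{n/2}f(-2T\xi)$. For $t\in J_j$ put
$$
s=-T^2/t,\qquad \theta=t/T\in[1,2),\qquad\text{so that}\quad dt=\theta^2ds .
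$$
We have $\mathcal Lx\mathcal L^{-1}=-2TD$ and $\mathcal LD\mathcal L^{-1}=x/2T$. Hence $\mathcal L(x+2tD)\mathcal L^{-1}=\theta(x+2sD)$, and
\begin{equation}\label{eq:lens}
\mathcal L\,q[t]\,\mathcal L^{-1}=q(\theta\,\cdot)[s].
\end{equation}
Let $r_\theta=\operatorname{diag}\big(\theta v_a(\theta x)/v_a(x)\big)$. The entries of $r_\theta$ and $r_\theta^{-1}$ are polynomials in $\la\theta x^a\ra^{-2}$ and in $\la x^a\ra^{-2}$ respectively, with coefficients smooth in $\theta$. So $r_\theta^{\pm1}$ and $U(\theta\,\cdot)$ are $C^1$ functions of $\theta\in[1,2]$ with values in $\mW$. By Lemma~\ref{lem:BV} they define admissible operators $r^{\pm1}$ and $\widetilde\mU$ in the time variable $s$, uniformly in $j$. The following is now immediate from \eqref{eq:lens}.

\begin{lemma}\label{lem:lens}
Let $J\subset J_j$. The unitary maps $f\mapsto\mathcal Lf$ and $F(t)\mapsto\theta\mathcal LF(t(s))$ turn the position norm of an operator into the momentum norm. They turn $\mA$, $\mU$, $\mG_0$ into $r\mA$, $\widetilde\mU$, $r\mG_0r$.
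\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:free}]
The claim for $\mU$ follows from the two lemmas.

In the momentum norm, the component $\mA_a$ acts at fixed $\xi_a$. Up to a constant its kernel is
$$
\widehat v_a(\xi^a-\eta^a)\,\delta(E+|\xi^a|^2-|\eta^a|^2).
$$
The integral of its absolute value in $(E,\xi^a)$ is bounded. The integral in $\eta^a$ is over a sphere of radius $\varrho=|\eta^a|$, and is
$$
\les\varrho^{-1}\min(\varrho^{d-1},1)\leq\omega(\varrho):=\min(\varrho,\varrho^{-1}).
$$
By H\"older's inequality,
$$
\|\Psi\mA_af\|_p^p\les\int\omega(|\eta^a|)^{p-1}|\widehat f(\eta)|^p\,d\eta .
$$
So $\mA$ is admissible in the momentum norm. In the position norm, Lemma~\ref{lem:lens} bounds the contribution of $J_j$ by $\int\omega(|x^a|/2^{j+1})^{p-1}|f|^p\,dx$. These weights have a bounded sum in $j$ since $p>1$.

We turn to the entries $(\mG_0)_{ab}$. If $a\cap b=\emptyset$, then $v_a[t]$ and $v_b[t']$ commute, and
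$$
(\mG_0)_{ab}F(t)=i\int v_b[t']\,\one_{t'<t}\,v_a[t]F(t')\,dt' .
$$
This is the composition of $\mA_a$ (with $t'$ as a parameter), the cutoff $\one_{t'<t}$, and $\mA_b^*$ (with $t$ as a parameter). It is admissible in both norms.

Now let $a\cap b\neq\emptyset$. Then, as in \cite{IO},
\begin{equation}\label{eq:IO}
\|v_ae^{-i\tau H_0}v_b\|_{L^2\to L^2}\les\la\tau\ra^{-d/2}.
\end{equation}
Indeed, the evolution in $x_a$ commutes with $v_a$ and can be discarded. For fixed $x_a$, (G2) shows that $v_b$ has bounded norm in $L^2(X^a)$. So $v_ae^{i\tau\Delta_{X^a}}v_b$ has Hilbert--Schmidt norm $\les|\tau|^{-d/2}$ on $L^2(X^a)$.

For the momentum norm, split the kernel smoothly into a piece with $0<t-t'\les1$ and pieces with cutoffs $\chi(2^{-k}(t-t'))$, $k\geq1$, where $\chi\in C_c^\infty(0,\infty)$. The first piece is admissible by Minkowski's inequality in the Schr\"odinger picture. By Fourier inversion of $\chi$, the $k$th piece is an integral of the operators $e^{i\mu t}\mA_a\mA_b^*e^{-i\mu t}$ against a measure of bounded mass. So these pieces are uniformly admissible. Their $L^2$ norms are $\les2^{-k/2}$ by \eqref{eq:IO}, and we can sum by \eqref{eq:interp}.

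For the position norm, consider the blocks $\one_{J_j}(\mG_0)_{ab}\one_{J_l}$ with $j\geq l$. For $j=l$ they are uniformly admissible by Lemma~\ref{lem:lens} and the momentum case. For $j>l$ they equal $i\one_{J_j}\mA_a\mA_b^*\one_{J_l}$, and are again uniformly admissible. This controls the diagonals $j=l$ and $j=l+1$, as the norm is an $\ell^p$ sum in $j$. For $j\geq l+2$ the $L^2$ norm is $\les2^{-j/2}$ by \eqref{eq:IO}, and these blocks are summable by \eqref{eq:interp}.
\end{proof}

The same commutation handles interacting clusters, provided they are decoupled from each other.

\begin{lemma}\label{lem:clusters}
Assume Proposition~\ref{prop:main} for all systems of fewer than $N$ particles. If $H$ is subcritical and $\alpha$ is proper, then $\mG_{V^\alpha}$ is admissible in both norms.
\end{lemma}

\begin{proof}
Let $C_1$ be a block of $\alpha$ and $C_2$ its complement. The potentials in $V^\alpha$ define subcritical systems on $C_1$ and on $C_2$. Denote their operators $\Omega(t,t_1)$, $\mG_V$, $\mA_V$ by $\Omega_i(t)$, $\mG^i$, $\mA^i$. They act only in the spatial variable $x^{C_i}$, and $\mG^i$, $\mA^i$ are admissible by hypothesis.

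Multiplication by $\Omega_i(t)$ is admissible. Indeed, with $v$ and $U$ restricted to the pairs in $C_i$,
$$
\Omega_i(t)F(t)=F(t)-i\int v[t']^*U[t']\,\one_{t'<t}\,v[t']\Omega_i(t')F(t)\,dt' ,
$$
and the integral is the composition of $\mA^i$, the cutoff, $\mU$ and $\mA^*$. By taking adjoints, multiplication by $\Omega_i(t)^{-1}$ is admissible as well.

If $a,b\subset C_1$, then $(\mG_{V^\alpha})_{ab}=\Omega_2\,\mG^1_{ab}\,\Omega_2^{-1}$ is admissible. If $a\subset C_1$ and $b\subset C_2$, then by (G1) the kernel of $(\mG_{V^\alpha})_{ab}$ is
$$
i\,\Omega_2(t)\,\big(v_b[t']\Omega_2(t')\big)^*\,\one_{t'<t}\,\big(v_a[t]\Omega_1(t)\big)\,\Omega_1(t')^{-1},
$$
which is a composition of five admissible operators. The same holds with $C_1$ and $C_2$ interchanged. These are the only entries that occur on the right side of
$$
\mG_{V^\alpha}=\mG_0-\mG_0\mU^\alpha\mG_0+\mG_0\mU^\alpha\mG_{V^\alpha}\mU^\alpha\mG_0 ,
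$$
so all entries are admissible.
\end{proof}

\section{Cluster expansions for the resolvent and $M(z)$}\label{sec:M}

For $z$ in the upper half plane $\C_+$, let $R_0(z)=(H_0-z)^{-1}$ and
$$
\Gamma_V(z)=v(H-z)^{-1}v^*,\qquad M(z)=I+U\Gamma_0(z).
$$
Then $M(z)^{-1}=I-U\Gamma_V(z)$ and $\Gamma_V(z)=\Gamma_0(z)M(z)^{-1}$. We write $M^\alpha(z)$ when $U$ is replaced by $U^\alpha$.

\begin{lemma}\label{lem:stat}
The operator $\mG_V$ is admissible in the momentum norm if and only if $\sup_{z\in\C_+}\|\Gamma_V(z)\|_{\hL^p\to\hL^p}<\infty$ for all $1<p<\infty$. Moreover, $\Gamma_0(z)$ and $\Gamma_0(z)^*$ extend strongly continuously on $L^2$ to $\overline{\C_+}$.
\end{lemma}

\begin{proof}
Insert the factor $e^{-\epsilon|t-t'|}$ in the kernel of $\mG_V$. This does not increase the momentum norm, since the factor is an average of modulations $e^{i\mu(t-t')}$. On the whole time axis, in the Schr\"odinger picture, $\Phi$ turns the resulting operator into multiplication by $\Gamma_V(E+i\epsilon)$. Letting $J$ increase to $\R$ gives one implication, and letting $\epsilon\to0$ gives the other.

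The entries of $\Gamma_0$ with $a\cap b\neq\emptyset$ are norm continuous by \eqref{eq:IO}. If $a\cap b=\emptyset$, write $H_0=h^a+h^b+h'$ with $h^a=-\Delta_{X^a}$ and $h^b=-\Delta_{X^b}$. Then
$$
v_aR_0(z)v_bf=i\int_0^\infty e^{-i\tau h^b}v_b\big[e^{i\tau(z-h')}v_ae^{-i\tau h^a}f\big]\,d\tau .
$$
Since $\mA$ is bounded on $L^2$, the bracket is a continuous function of $z\in\overline{\C_+}$ with values in $L^2_{\tau,x}$, and the outer operator is bounded on that space. The adjoint is treated in the same way.
\end{proof}

Let $\fK$ be the space of functions on $\C_+$, with values in the compact operators on $L^2$, which extend norm continuously to $\overline{\C_+}$ and vanish at infinity. It is closed under uniform limits. A \emph{word} is a function
$$
w(z)=q_0R_1q_1\cdots R_kq_k,\qquad k\geq1 .
$$
Here each $R_i$ is $R_0(z)$ or $R_0(\bar z)$, and $q_i$ is a continuous function of $x^{a_i}$. We require $|q_i|\les v_{a_i}^2$ for $0<i<k$ and $|q_i|\les v_{a_i}$ for $i=0,k$. The word is \emph{connected} if the pairs $a_0,\dots,a_k$ form a connected graph on $\{1,\dots,N\}$.

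\begin{lemma}\label{lem:words}
Every connected word belongs to $\fK$.
\end{lemma}

\begin{proof}
With $z=E+i\epsilon$, each $R_i$ has the form $\pm i\int_{\pm\tau_i>0}e^{i\tau_i(E-H_0)-\epsilon|\tau_i|}\,d\tau_i$. Let $w_L$ be the word with all these integrals restricted to $|\tau_i|<L$. Then $w_L(z)\to w(z)$ for each $z\in\C_+$. It suffices to show that $w_L\in\fK$ and that, for $L\geq2$,
\begin{equation}\label{eq:long}
\sup_{z\in\C_+}\|w_{2L}(z)-w_L(z)\|\les L^{-1/2}(\log L)^k .
\end{equation}

We first show that $w_L\in\fK$. Each truncated resolvent is a function of $(H_0-E,\epsilon)$ of class $C_0(\R\times[0,\infty))$. By uniform approximation it is enough to treat
$$
q_0\phi_1(H_0-E)q_1\cdots\phi_k(H_0-E)q_k
$$
with $\phi_i\in C_c^\infty(\R)$ and $\widehat q_i\in C_c^\infty(X^{a_i})$. This is norm continuous in $E$, and vanishes for very negative $E$. Each $\phi_i(H_0-E)$ is convolution with a Schwartz function. So the kernel decays rapidly in $x-y$ and in every $x^{a_i}$, and it is Hilbert--Schmidt by (G3).

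For large $E$, the momentum has size $E^{1/2}$ and changes by $O(1)$ along the product. By (G3) we may split the input into parts on each of which $|\xi^{a_i}|\gtrsim E^{1/2}$ for one index $i$. This remains true at every stage of the product. Schur's test gives
$$
\big\|q_i\,\phi(H_0-E)\one_{|D^{a_i}|>\Lambda}\big\|\les\Lambda^{-1/2},
$$
and the same bound holds with the factors reversed. Since $q_i$ stands next to some $\phi$, the product tends to zero as $E\to\infty$.

We now prove \eqref{eq:long}. The difference is a finite sum of integrals in $\tau$ with weights
$$
h(\tau)=e^{-\epsilon\sum|\tau_i|}\prod_i\one_{I_i}(\tau_i).
$$
Here $I_i\subset[-2L,2L]$ are intervals, one of which lies in $\{|\tau|\geq L\}$. Mollify each $\one_{I_i}$ at scale $L^{-k}$. This changes $h$ by $O(L^{-1})$ in $L^1$, which is acceptable. The new weight is the Fourier transform of a measure of mass $O((\log L)^k)$.

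Put $\tau_i=t_{i-1}-t_i$. By Plancherel's theorem in time, the supremum over $E$ of the norm of such a term is the norm on $L^2_{t,x}\times L^2_{t,x}$ of the form
\begin{equation}\label{eq:form}
\int h\,\big\la q_0[t_0]\,q_1[t_1]\cdots q_k[t_k]F(t_k),G(t_0)\big\ra\,dt_0\cdots dt_k .
\end{equation}
We may take $F$ and $G$ compactly supported in time, and so restrict all $t_i$ to one bounded interval.

Let $\prec$ be the partial order on $\{0,\dots,k\}$ generated by declaring $i\prec j$ when $i<j$ and $a_i\cap a_j\neq\emptyset$. By (G1), factors with incomparable indices commute. Hence the product in \eqref{eq:form} may be written in any order compatible with $\prec$.

Call $(i,j)$ a link if $i\prec j$ and no index lies strictly between them in this order. For a link, $a_i\cap a_j\neq\emptyset$. Since the word is connected, any two indices are joined by a path of at most $k$ links. So at each point of the support of $h$, some link has $|t_i-t_j|\geq L/2k$.

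Take $\chi\in C_c^\infty(-\frac1{2k},\frac1{2k})$ equal to one near zero. The product of $\chi((t_i-t_j)/L)$ over all links vanishes on the support of $h$. Write one minus this product as a telescoping sum. In each term, absorb the factors $\chi$ into $h$, and expand $h$ in exponentials. It remains to bound \eqref{eq:form} by $O(L^{-1/2})$ when
$$
h=e^{i\mu\cdot t}(1-\chi)\big((t_i-t_j)/L\big)
$$
for a single link $(i,j)$, uniformly in $\mu\in\R^{k+1}$.

Reorder the factors as follows. First list the indices $l\prec j$ other than $i$, then $i$, then $j$, then the rest, with each group in increasing order. This is compatible with $\prec$ because $(i,j)$ is a link. The index $k$ comes last unless $j=k$. We move the minimal index $0$ to the front unless $i=0$.

The integral now factors. For $l\notin\{0,k,i,j\}$, the operator $\int e^{i\mu_lt}q_l[t]\,dt$ is bounded on $L^2(X)$, since it is $\mA_{a_l}^*$ times a bounded operator times $\mA_{a_l}$. If $0\neq i$, the $t_0$ integral gives a vector of norm $\les\|G\|_2$. If $k\neq j$, the $t_k$ integral gives a vector of norm $\les\|F\|_2$. The adjacent factors $i$ and $j$ contain the kernel
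$$
(1-\chi)\big((t_i-t_j)/L\big)\,v_{a_i}[t_i]\,v_{a_j}[t_j],
$$
which has norm $O(L^{-1/2})$ on $L^2_{t,x}$ by \eqref{eq:IO}. Up to bounded operators, this kernel is composed on the right with $\mA_{a_j}$, or with $F$ if $j=k$. On the left it is composed with $\mA_{a_i}^*$, or paired with $G$ if $i=0$. This proves \eqref{eq:long}.
\end{proof}

We use this to build a parametrix from the proper partitions. The numbers $\mu_\alpha=(-1)^{|\alpha|-1}(|\alpha|-1)!$ are the values of the M\"obius function of the partition lattice. That is, for every proper partition $\beta$,
\begin{equation}\label{eq:mobius}
\sum_{\alpha\geq\beta}\mu_\alpha=0,
\end{equation}
where the sum is over all partitions coarser than or equal to $\beta$. In particular $\sum_{|\alpha|\geq2}\mu_\alpha=-1$. Define
$$
P(z)=-\sum_{|\alpha|\geq2}\mu_\alpha M^\alpha(z)^{-1}.
$$

\begin{lemma}\label{lem:param}
Assume that $M^\alpha(z)^{-1}$ is bounded on $L^2$, uniformly in $z\in\C_+$, for every proper $\alpha$. Then $MP=I+K_1$ and $PM=I+K_2$ with $K_1,K_2\in\fK$.
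\end{lemma}

\begin{proof}
We have
$$
K_1=-\sum_{|\alpha|\geq2}\mu_\alpha(U-U^\alpha)\Gamma_0(M^\alpha)^{-1}.
$$
For small $\delta>0$, the series
$$
(M^\alpha)^{-1}=\delta\sum_{l\geq0}\big(I-\delta (M^\alpha)^*M^\alpha\big)^l(M^\alpha)^*
$$
converges uniformly in $z$ for all proper $\alpha$. A partial sum has the form $Q(U^\alpha)$, where $Q$ is a noncommutative polynomial in its argument, $\Gamma_0$ and $\Gamma_0^*$, and $Q$ does not depend on $\alpha$. So $K_1$ is a uniform limit of expressions
$$
-U\Gamma_0\sum_\alpha\mu_\alpha Q(U^\alpha)+\sum_\alpha\mu_\alpha U^\alpha\Gamma_0Q(U^\alpha).
$$
Here we have included the partition with one block, whose two contributions cancel.

Expand both sums into monomials in the individual $U_a$. Let $\beta$ be the partition into connected components of the graph formed by the pairs in a given monomial. The monomial occurs exactly for $\alpha\geq\beta$. By \eqref{eq:mobius} it cancels unless the graph is connected. Thus the matrix entries of both terms are finite sums of connected words, and Lemma~\ref{lem:words} applies. The proof for $K_2$ is the same.
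\end{proof}

To invert $M$ at positive energies we quote two results on $N$-body operators. By Froese and Herbst \cite{FH}, $H$ has no positive eigenvalues or thresholds. By the Rellich theorem of \cite{AIIS}, if $E$ is not a threshold, then every solution of $H\psi=E\psi$ with
\begin{equation}\label{eq:rellich}
\lim_{R\to\infty}R^{-1}\int_{|x|<R}|\psi|^2\,dx=0
\end{equation}
lies in $L^2$. Hence for $E>0$ such a solution is zero.

\begin{prop}\label{prop:M}
Assume that $\mG_{V^\alpha}$ is admissible in the momentum norm for every proper $\alpha$. Assume also that for each $\chi\in C_c(X)$,
\begin{equation}\label{eq:coercive}
\|\chi f\|_2^2\leq C_\chi\la Hf,f\ra,\qquad f\in H^2(X).
\end{equation}
Then $M^{-1}-P\in\fK$, and $M(z)^{-1}$ is bounded on $\hL^p$ uniformly in $z\in\C_+$ for each $1<p<\infty$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:stat}, the operators $M$, $P$, $K_1$, $K_2$ are uniformly bounded on each $\hL^p$, and Lemma~\ref{lem:param} applies.

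We begin with $p=2$. If the bound fails, there are $z_l\in\C_+$ and unit vectors $\phi_l$ with $M(z_l)\phi_l\to0$. Then $\phi_l+K_2(z_l)\phi_l\to0$. Since $K_2\in\fK$, the $z_l$ are bounded, and along a subsequence $z_l\to E$ and $\phi_l\to\phi\neq0$. By strong continuity $M(E)\phi=0$, so $E$ is real.

Put $\psi_\epsilon=R_0(E+i\epsilon)v^*\phi$. Then $v\psi_\epsilon=\Gamma_0(E+i\epsilon)\phi$ converges in $L^2$ as $\epsilon\to0$. So $\psi_\epsilon$ has a limit $\psi$ in $L^2_{loc}$, and $\phi=-Uv\psi$. From $(H-E-i\epsilon)\psi_\epsilon=v^*M(E+i\epsilon)\phi$ we get $H\psi=E\psi$ and
\begin{equation}\label{eq:energy}
\la(H-E-i\epsilon)\psi_\epsilon,\psi_\epsilon\ra\to0 .
\end{equation}
We show that $\psi=0$, which is a contradiction. If $E\leq0$, this follows from the real part of \eqref{eq:energy} and \eqref{eq:coercive}.

Let $E>0$. The maps $\phi\mapsto\psi_\epsilon$ and $\phi\mapsto\psi$ make sense for every $\phi\in L^2$, and they define seminorms
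$$
n_1(\phi)=\limsup_{R\to\infty}R^{-1/2}\|\psi\|_{L^2(|x|<R)},\qquad n_2(\phi)=\limsup_{\epsilon\to0}\epsilon^{1/2}\|\psi_\epsilon\|_2 .
$$
Both are $\les\|\phi\|_2$. For $n_2$ this holds because $\epsilon\|\psi_\epsilon\|_2^2=\operatorname{Im}\la\Gamma_0(E+i\epsilon)\phi,\phi\ra$. For $n_1$, take the Fourier transform in $x_a$ of $R_0(E+i\epsilon)v_a\phi_a$. For $\operatorname{Re}\zeta\leq E$ and $0<\operatorname{Im}\zeta\leq1$, the kernel of $(-\Delta_{X^a}-\zeta)^{-1}$ is $O(|y|^{2-d}+|y|^{(1-d)/2})$. It is therefore an $L^1$ function plus a function whose $L^2$ norm on any ball of radius $R\geq1$ is $O(R^{1/2})$. Since $v_a\in L^2\cap L^\infty(X^a)$, this gives $\|R_0v_a\phi_a\|_{L^2(|x^a|<R)}\les R^{1/2}\|\phi_a\|_2$.

For Schwartz $\phi$, each seminorm is a fixed positive multiple of the $L^2$ norm of $\widehat{v^*\phi}$ on the sphere $|\xi|^2=E$. For $n_1$ this is the far field expansion of the free resolvent. By density, $n_1=cn_2$ for all $\phi$. For our $\phi$, the imaginary part of \eqref{eq:energy} gives $n_2(\phi)=0$. So \eqref{eq:rellich} holds and $\psi=0$. This proves the bound for $p=2$.

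By strong continuity, $M(E)$ and $M(E)^*$ are bounded below for real $E$. Hence $M^{-1}$ is bounded and strongly continuous on $\overline{\C_+}$, and $M^{-1}-P=-M^{-1}K_1\in\fK$.

Now fix $p$. Let
\begin{equation}\label{eq:Pi}
\Pi=\chi(x/\Lambda)\chi(D/\Lambda),\qquad \chi\in C_c^\infty(X),\quad\chi(0)=1 .
\end{equation}
These operators are bounded on every $\hL^q$ uniformly in $\Lambda$. Each has a Schwartz kernel, and $\Pi,\Pi^*\to I$ strongly on $L^2$ as $\Lambda\to\infty$. Thus $B_1=(I-\Pi)K_1$ and $B_2=K_2(I-\Pi)$ tend to zero in $L^2$ operator norm, uniformly in $z$. By \eqref{eq:interp} we can fix $\Lambda$ so that they have norm at most $\frac12$ on $L^2$ and on $\hL^p$. Lemma~\ref{lem:param} gives
$$
M^{-1}(I+B_1)=P-M^{-1}\Pi K_1,\qquad (I+B_2)M^{-1}=P-K_2\Pi M^{-1}.
$$
Substituting the first identity into the second,
$$
M^{-1}=(I+B_2)^{-1}\Big[P-K_2\big(\Pi P-\Pi M^{-1}\Pi K_1\big)(I+B_1)^{-1}\Big].
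$$
Since $\Pi$ maps $\hL^p$ to $L^2$ and $L^2$ to $\hL^p$, the $L^2$ bound controls $\Pi M^{-1}\Pi$ on $\hL^p$.
\end{proof}

\section{Proof of Proposition~\ref{prop:main} and of the necessity in Theorem~\ref{thm:main}}\label{sec:main}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We use induction on $N$, the case of one particle being trivial. By Lemma~\ref{lem:clusters}, $\mG_{V^\alpha}$ is admissible in both norms for proper $\alpha$. Subcriticality and Hardy's inequality give \eqref{eq:coercive}. Proposition~\ref{prop:M} and Lemma~\ref{lem:stat} now prove the claim for the momentum norm, for every subcritical $N$-particle system.

We turn to the position norm. If $J$ is split into two intervals, then $\mM$ is block lower triangular, and its diagonal blocks are the operators $\mM$ of the two intervals. Since $\mM$ is admissible, bounds for $\mM^{-1}$ on the two intervals give a bound on $J$. We refer to this as gluing.

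\emph{One time scale.} Fix $p$ and let $J\subset J_j$. By Lemma~\ref{lem:lens}, $\mM$ becomes
$$
I+\widetilde\mU r\mG_0r=r^{-1}\big(I+U^{(\theta(s))}[s]\,\mG_0\big)r,\qquad U^{(\theta)}=r_\theta^2\,U(\theta\,\cdot).
$$
Note that $v^*U^{(\theta)}v=\theta^2V(\theta x)$, and that $H_0+\theta^2V(\theta x)$ is subcritical by scaling. So for fixed $\theta_0\in[1,2]$, the operator $I+U^{(\theta_0)}[s]\,\mG_0$ has an admissible inverse in the momentum norm.

If $|\theta-\theta_0|<\delta$ on $J$, then by Lemma~\ref{lem:BV} multiplication by $(U^{(\theta(s))}-U^{(\theta_0)})[s]$ has norm $O(\delta)$. For small $\delta$, depending on $\theta_0$ and $p$ but not on $j$, a Neumann series then bounds $\|\mM^{-1}\|_p$. Finitely many such neighborhoods cover $[1,2]$. By gluing, $\|\mM^{-1}\|_p$ is bounded uniformly over all $j$ and all $J\subset J_j\cup J_{j+1}$.

\emph{All time scales.} Let
$$
\mP=-\sum_{|\alpha|\geq2}\mu_\alpha(I-\mU^\alpha\mG_{V^\alpha}),\qquad \mK=\mM^{-1}-\mP,\qquad \mK^\sharp=\sum_{|j-l|\leq1}\one_{J_j}\mK\one_{J_l}.
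$$
Then $\mP$ is admissible by the induction hypothesis, and $\mK^\sharp$ is admissible by the previous step.

In the Schr\"odinger picture, $\mK$ is the restriction to $J$ of the Fourier multiplier in time with symbol $K(E)=M(E)^{-1}-P(E)$. By Proposition~\ref{prop:M}, this symbol is uniformly continuous in norm. Given $\delta>0$, convolution with a Fej\'er kernel approximates it uniformly within $\delta$. The approximating operator only couples times with $|t-t'|\leq L$, for some $L=L(\delta)$. It is therefore unchanged by the operation $\sharp$ when $J\subset[2^{j_0},\infty)$ and $2^{j_0}>L$. That operation has norm at most $3$ on $L^2$ operators, so $\|\mK-\mK^\sharp\|_2\leq4\delta$ for such $J$.

Consider
$$
\mathcal E=\mM(\mP+\mK^\sharp)-I=\mM(\mK^\sharp-\mK).
$$
The first expression shows that $\mathcal E$ is admissible, with bounds independent of $j_0$. The second shows that $\|\mathcal E\|_2\les\delta$. By \eqref{eq:interp}, we can choose $\delta$ so that $\|\mathcal E\|_2$ and $\|\mathcal E\|_p$ are at most $\frac12$. Then
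$$
\mM^{-1}=(\mP+\mK^\sharp)(I+\mathcal E)^{-1}
$$
is bounded uniformly over $J\subset[2^{j_0},\infty)$. Gluing with the finitely many intervals $J_j$, $j<j_0$, finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, ii) implies i)]
Under ii) the operator $W_+$ is unitary. By \eqref{eq:inter}, $H\geq0$, and for $1<p<2$,
$$
\|e^{-tH}\|_{L^p\to L^{p'}}\les t^{-n(\frac1p-\frac12)} .
$$
Let $C$ be a set of at least two particles. By \eqref{eq:translate}, translates of $e^{-tH}$ converge strongly to $e^{-tH^C}\otimes e^{t\Delta_{X_C}}$. Testing on product functions, we find that $H^C\geq0$ and that $e^{-tH^C}$ obeys the same bound with $n$ replaced by $\dim X^C\geq3$. For $p$ close to $1$ this bound is integrable at infinity. Hence $\chi(H^C+\epsilon)^{-1}\chi$ is bounded uniformly in $\epsilon>0$ for $\chi\in C_c(X^C)$. This is \eqref{eq:coercive} for $H^C$.

We show by induction on $|C|$ that $H^C$ is subcritical. Suppose that all smaller clusters are. Then Proposition~\ref{prop:main} applies to each proper partition of $C$, so $H^C$ satisfies the hypotheses of Proposition~\ref{prop:M}. Thus $v(H^C+\epsilon)^{-1}v^*$ is bounded uniformly in $\epsilon>0$, which means that $v^*v\les H^C$. Therefore $-\Delta_{X^C}=H^C-v^*Uv\les H^C$.
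\end{proof}

\section{Proof of Theorem~\ref{thm:end}}\label{sec:end}

If the interacting pairs are disjoint, then $W_\pm$ is a tensor product of two-body wave operators and an identity. Zero energy is regular for each pair, so the bounds follow from \cite{Yaj1,Yaj3}.

Now suppose that $V_a,V_b\not\equiv0$ for two distinct overlapping pairs, and that a wave operator is bounded on $L^1$ or $L^\infty$. For Schwartz data, the integral $\int\|V(\cdot+\lambda y)e^{-itH_0}f\|_2\,dt$ in Cook's method converges uniformly in $\lambda$. By \eqref{eq:translate}, the wave operator of the cluster $a\cup b$, tensored with the identity, is thus a strong limit of translates of $W_\pm$. So we may assume that $N=3$.

By conjugation and duality, $W_-$ or $W_-^*$ is bounded on $L^1$. Let $S=W_+^*W_-$. As $t\to+\infty$,
$$
W_-e^{-itH_0}f-e^{-itH_0}Sf\to0,\qquad W_-^*e^{-itH_0}f-e^{-itH_0}S^*f\to0
$$
in $L^2$. Moreover $(2t)^{n/2}|e^{-itH_0}g|(2t\xi)\to|\widehat g(\xi)|$ in $L^2$, and also in $L^1$ if $g$ is Schwartz. By Fatou's lemma, $S$ or $S^*$ is bounded from Schwartz functions with the $\hL^1$ norm to $\hL^1$. Since $S^*f=\overline{S\bar f}$, in either case
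\begin{equation}\label{eq:S1}
\|\widehat{Sf}\|_1\les\|\widehat f\|_1
\end{equation}
for Schwartz $f$. We show that this is false.

We use the momentum norm and the Schr\"odinger picture on the whole time axis. By \eqref{eq:Omega}, $S=I-i\mA^*\mT\mA$ with $\mT=\mM^{-1}\mU$. Write $\mG_0=\mG^\circ+\mG'$, where $\mG^\circ$ is the diagonal part. The operator $\mT^\circ=(I+\mU\mG^\circ)^{-1}\mU$ is admissible by the two-body case. From $\mT=\mT^\circ-\mT^\circ\mG'\mT=\mT^\circ-\mT\mG'\mT^\circ$ we get Faddeev's expansion
\begin{equation}\label{eq:fad}
\mT=\mT^\circ-\mT^\circ\mG'\mT^\circ+\mT^\circ\mG'\mT\mG'\mT^\circ .
\end{equation}

For a pair $c$, let $T_c(k,k';e)$ be the momentum kernel of $V_c-V_c(H^c-e-i0)^{-1}V_c$. The operator $v_c\mT^\circ_{cc}v_c$ acts by this kernel with $e=E-|\xi_c|^2$. By standard two-body theory, \cite{RS}, $T_c$ is smooth for $e>0$ and is Schwartz in $k$, locally uniformly in $(k',e)$. As $e\to\infty$ it approaches a multiple of $\widehat V_c(k-k')$. So $T_a$ and $T_b$ do not vanish identically on the shell $|k|^2=|k'|^2=e$.

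\emph{Choice of momenta.} For $a'\neq b'$ we have $X=X^{a'}\oplus X^{b'}$. Let $\zeta_{a'b'}(\xi,\eta)$ be the point where $\xi+X^{a'}$ meets $\eta+X^{b'}$, and put $\rho_{a'b'}=|\zeta_{a'b'}|^2-|\eta|^2$. Consider the triples
$$
\eta,\qquad\zeta=\eta+k,\qquad\xi=\zeta+l,\qquad\text{with }k\in X^b,\ l\in X^a,
$$
such that $|\eta|=|\zeta|=|\xi|$ and $\zeta^a,\zeta^b\neq0$. They form a connected analytic manifold, on which $(\zeta^a,\zeta^b)$ vary independently. We choose a triple $(\eta_0,\zeta_0,\xi_0)$ satisfying the following conditions, and put $E_0=|\eta_0|^2$.
\begin{enumerate}[(1)]
\item $T_a(\xi^a,\zeta^a;|\zeta^a|^2)\,T_b(\zeta^b,\eta^b;|\zeta^b|^2)\neq0$.
\item $\eta^c\neq0$, $\xi^c\neq0$ and $\xi_c\neq\eta_c$ for every pair $c$.
\item For $a'\neq b'$, the point of $(\eta+X^{b'})\cap X_{a'}$ does not have length $|\eta|$.
\item $\rho_{a'b'}(\xi,\eta)\neq0$ for $(a',b')\neq(a,b)$.
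\end{enumerate}
Condition (1) holds on a nonempty open set. Each of the others excludes the zero set of a polynomial, so it suffices to check that these polynomials do not vanish identically on the manifold. For (2), take $k=0$ or $l=0$. For (3), the point in question depends only on $\eta_{b'}$.

For (4), write $\xi-\eta=k'+l'$ with $k'\in X^{b'}$ and $l'\in X^{a'}$, so that $\rho_{a'b'}=2\eta\cdot k'+|k'|^2$. If $b\notin\{a',b'\}$, take $l=0$ and $k\neq0$. Then $k'\notin X^b$, so $\rho_{a'b'}$ changes when we translate the triple along $X_b$. The case $a\notin\{a',b'\}$ is the same, with $k=0$ and $l\neq0$. Finally $\rho_{ba}=-2k\cdot l$, which is not identically zero by (G2).

\emph{The test function.} Let $\widehat f(\eta)=L^{n}\varphi(L(\eta-\eta_0))$, where $0\leq\varphi\in C_c^\infty$, $\varphi(0)>0$ and $L$ is large. Then $\|\widehat f\|_1\les1$. From now on $\rho_{a'b'}$ means $\rho_{a'b'}(\xi,\eta_0)$, which is a function of $\xi_{a'}$.

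Up to a constant, the space-time Fourier transform of $v_{b'}(\mT^\circ\mA f)_{b'}$ is
$$
\sigma_{b'}(E,\zeta)=\int\delta(E-|\eta^{b'}|^2-|\zeta_{b'}|^2)\,T_{b'}(\zeta^{b'},\eta^{b'};|\eta^{b'}|^2)\,\widehat f(\eta^{b'}+\zeta_{b'})\,d\eta^{b'} .
$$
It is supported where $|E-E_0|+|\zeta_{b'}-(\eta_0)_{b'}|\les L^{-1}$. Since $n=2d$, it has size $O(L^{d+1})$ and $\zeta$-gradient $O(L^{d+2})$, with rapid decay in $\zeta$.

For $a'\neq b'$ and $h\in C^1(X^{a'})$, we claim that for every $\ell$,
\begin{equation}\label{eq:pole}
\bigg|\int\frac{h(\zeta^{a'})\,\sigma_{b'}(E,\zeta^{a'}+\xi_{a'})}{|\zeta^{a'}|^2+|\xi_{a'}|^2-E-i0}\,d\zeta^{a'}\bigg|\les\frac{L\,\la\xi_{a'}\ra^{-\ell}}{|\rho_{a'b'}|+L^{-1}}\,\|h\|_{C^1},
\end{equation}
where the norm of $h$ is taken on the region of integration. That region is a ball of radius $O(L^{-1})$, on which the denominator is $\rho_{a'b'}+O(\la\xi_{a'}\ra L^{-1})$. This proves \eqref{eq:pole} when $|\rho_{a'b'}|\gg L^{-1}$. Otherwise, by (3), the gradient $2\zeta^{a'}$ of the denominator has size one, and the usual estimate for a principal value gives the bound $L^2$.

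The function $\rho_{a'b'}$ vanishes simply on a sphere, because $\eta_0^{b'}\neq0$. Taking $h=\widehat v_{a'}(\xi^{a'}-\cdot)$ in \eqref{eq:pole}, we see that $F=\Phi\,\mG'\mT^\circ\mA f$ satisfies
\begin{equation}\label{eq:F}
\|F(E)\|_{L^2(X)}\les L^{3/2},\qquad F(E)=0\ \text{ unless }|E-E_0|\les L^{-1}.
\end{equation}

Fix a small $\kappa>0$ and a large $C_0$. For $A>C_0$ let
$$
\Sigma=\big\{\xi:\ |\xi-\xi_0|<\kappa,\ \ \big||\xi|^2-E_0\big|<\kappa/L,\ \ C_0/L<|\rho_{ab}|<A/L\big\}.
$$
The gradients of $|\xi|^2$ and $\rho_{ab}$ are independent at $\xi_0$, since $\xi_0^a\neq0$. So $|\Sigma|\les AL^{-2}$. We estimate the $L^1(\Sigma)$ norm of each term of $\widehat{Sf}$ given by \eqref{eq:fad}, as $L\to\infty$ with $A$ fixed. Implicit constants do not depend on $A$.

By (2), $\widehat f$ and the terms $\sigma_c(|\xi|^2,\xi)$ coming from $\mT^\circ$ vanish on $\Sigma$.

The terms coming from $\mT^\circ\mG'\mT^\circ$ are constant multiples of the integrals in \eqref{eq:pole}, with $E=|\xi|^2$ and $h=T_{a'}(\xi^{a'},\cdot\,;|\xi^{a'}|^2)$. For $(a',b')\neq(a,b)$ they are $O(L)$ on $\Sigma$ by (4), and they contribute $O(A/L)$. For $(a,b)$, the denominator is within a factor of two of $\rho_{ab}$, and $T_aT_b$ is close to the nonzero constant in (1). Also $\int\delta(|\xi|^2-|\eta|^2)\widehat f(\eta)\,d\eta\gtrsim L$ on $\Sigma$. So this term has size $\gtrsim L/|\rho_{ab}|$, and its $L^1(\Sigma)$ norm is $\gtrsim\log(A/C_0)$.

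The last term is $\mA^*\mT^\circ\mG'\mT\Phi^*F$. As $N=3$, the entries of the symbol of $\mG'$ are connected words. By Lemma~\ref{lem:words} we can choose $\Pi$ as in \eqref{eq:Pi} with $\|(I-\Pi)\mG'\|_2\leq A^{-1/2}$. By \eqref{eq:F}, $\|F\|_{L^2_{E,x}}\les L$, so the part with $(I-\Pi)\mG'$ contributes
$$
\les|\Sigma|^{1/2}A^{-1/2}L\les1 .
$$
The operator $\Pi\mG'\mT$ acts at each fixed $E$, and maps $L^2$ to $\hL^4$. By \eqref{eq:F}, $\|\Psi\,\Pi\mG'\mT\Phi^*F\|_4\leq C_AL^{5/4}$. Since $\mA^*\mT^\circ$ is admissible, this part contributes $\les C_A|\Sigma|^{3/4}L^{5/4}$, which tends to zero.

Altogether $\liminf_{L\to\infty}\|\widehat{Sf}\|_1\geq c\log(A/C_0)-C$, with $c>0$ and $C$ independent of $A$. This contradicts \eqref{eq:S1} for large $A$. \qed

\begin{thebibliography}{99}

\bibitem{AIIS} T. Adachi, K. Itakura, K. Ito and E. Skibsted, \emph{New methods in spectral theory of $N$-body Schr\"odinger operators}, Rev. Math. Phys. 33 (2021), 2150015.

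\bibitem{BS} M. Beceanu and W. Schlag, \emph{Structure formulas for wave operators}, Amer. J. Math. 142 (2020).

\bibitem{CF} P. Cartier and D. Foata, \emph{Probl\`emes combinatoires de commutation et r\'earrangements}, Lecture Notes in Math. 85, Springer, 1969.

\bibitem{CMY} H. Cheng, C. Miao and X. Yao, \emph{Endpoint mapping properties of wave operators for Schr\"odinger operators in dimensions $n\geq3$}, arXiv:2610.00869.

\bibitem{CSWY} H. Cheng, A. Soffer, Z. Wu and X. Yao, \emph{The $L^p$-boundedness of wave operators for higher order Schr\"odinger operator with zero singularities in low even dimensions}, arXiv:2611.35476.

\bibitem{EG} M. B. Erdo\u{g}an and W. R. Green, \emph{The $L^p$-continuity of wave operators for higher order Schr\"odinger operators}, Adv. Math. 404 (2022).

\bibitem{EGL} M. B. Erdo\u{g}an, W. R. Green and K. LaMaster, \emph{$L^p$ boundedness of wave operators for higher order Schr\"odinger operators with threshold eigenvalues}, arXiv:2506.16378.

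\bibitem{Fad} L. D. Faddeev, \emph{Mathematical aspects of the three-body problem in the quantum scattering theory}, Israel Program for Scientific Translations, 1965.

\bibitem{FH} R. Froese and I. Herbst, \emph{Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. 87 (1982), 429--447.

\bibitem{GG} M. Goldberg and W. R. Green, \emph{The $L^p$ boundedness of wave operators for Schr\"odinger operators with threshold singularities}, Adv. Math. 303 (2016).

\bibitem{Gr} A. Gr\"unrock, \emph{An improved local well-posedness result for the modified KdV equation}, Int. Math. Res. Not. (2004).

\bibitem{Hag} G. A. Hagedorn, \emph{Asymptotic completeness for classes of two, three, and four particle Schr\"odinger operators}, Trans. Amer. Math. Soc. 258 (1980).

\bibitem{Hong} Y. Hong, \emph{Strichartz estimates for $N$-body Schr\"odinger operators with small potential interactions}, Discrete Contin. Dyn. Syst. 37 (2017).

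\bibitem{IO} R. J. Iorio and M. O'Carroll, \emph{Asymptotic completeness for multi-particle Schroedinger Hamiltonians with weak potentials}, Comm. Math. Phys. 27 (1972), 137--145.

\bibitem{JSS} J.-L. Journ\'e, A. Soffer and C. D. Sogge, \emph{Decay estimates for Schr\"odinger operators}, Comm. Pure Appl. Math. 44 (1991), 573--604.

\bibitem{Kato} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. 162 (1966), 258--279.

\bibitem{Lav} R. Lavine, \emph{Completeness of the wave operators in the repulsive $N$-body problem}, J. Math. Phys. 14 (1973).

\bibitem{Pol} W. N. Polyzou, \emph{Combinatorics, partitions, and many-body physics}, J. Math. Phys. 21 (1980).

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of modern mathematical physics}, vols. III and IV, Academic Press, 1979 and 1978.

\bibitem{RST} M. Rubin, R. Sugar and G. Tiktopoulos, \emph{Dispersion relations for three-particle scattering amplitudes. I}, Phys. Rev. 146 (1966).

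\bibitem{Sig} I. M. Sigal, \emph{Mathematical foundations of quantum scattering theory for multiparticle systems}, Mem. Amer. Math. Soc. 16 (1978), no. 209.

\bibitem{SS} I. M. Sigal and A. Soffer, \emph{The $N$-particle scattering problem: asymptotic completeness for short-range systems}, Ann. of Math. 126 (1987), 35--108.

\bibitem{SW} A. Soffer and X. Wu, \emph{$L^p$ boundedness of the scattering wave operators of Schr\"odinger dynamics with time-dependent potentials and applications}, preprint, 2020.

\bibitem{Yaj1} K. Yajima, \emph{The $W^{k,p}$-continuity of wave operators for Schr\"odinger operators}, J. Math. Soc. Japan 47 (1995), 551--581.

\bibitem{Yaj3} K. Yajima, \emph{The $W^{k,p}$-continuity of wave operators for Schr\"odinger operators. III. Even dimensional cases $m\geq4$}, J. Math. Sci. Univ. Tokyo 2 (1995), 311--346.

\end{thebibliography}

\end{document}
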